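\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm,longtable}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\e{\mathbf{e}}
\def\ee{\mathfrak{e}}
\def\ZZZ{\mathbb{Z}}
\def\QQQ{\mathbb{Q}}
\def\RRR{\mathbb{R}}
\def\CCC{\mathbb{C}}
\def\even{\mathrm{II}}
\def\FF{\mathcal{F}}
\def\DD{\mathcal{D}}
\def\ord{\operatorname{ord}}
\def\Pic{\operatorname{Pic}}
\def\nb{\medskip\noindent{\bf N.B.}\ }
\def\ex{\medskip\noindent{\bf Example.}\ }

\begin{document}

\title{Borcherds Products, Noether--Lefschetz Divisors\\
and the Effective Cone of the Moduli Space of K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper answers Peterson's question of whether the
Noether--Lefschetz divisors generate the effective cone of the moduli
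space of quasi--polarized K3 surfaces of degree $2d$.  We prove that
they do not, for $d=3$ and for every $d\ge 5$.  The cases $d=1,2,4$ are
left undecided.  The proof compares how deeply two kinds of automorphic
form can vanish along the unigonal divisor.  A form whose zeros are all
Noether--Lefschetz divisors is a singular theta lift, and pairing its
input with holomorphic modular forms bounds its order of vanishing, per
unit of weight, by a multiple of $d^{1/2}$.  A dimension count gives
forms for which this quantity grows at least like $d^{10/19}$.  In
particular, the discrepancy between the two cones is unbounded as the
degree grows.
\end{abstract}

\chapter*{Notation}

\begin{longtable}[l]{ll}
$a^\flat$ & The primitive part of a function $a$ on $I$;\\
$\DD$ & The period domain of $L$;\\
$\e(x)$, $q$ & $e^{2\pi ix}$ and $\e(\tau)$;\\
$f(m,\gamma)$ & A singular coefficient of a nearly holomorphic form;\\
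$\FF_{2d}$ & The moduli space $\Gamma\backslash\DD$;\\
$I$ & The set of pairs $(m,\gamma)$ indexing Heegner divisors;\\
$\even_{r,s}$ & The even unimodular lattice of signature $(r,s)$;\\
$\kappa$ & $(2\pi)^{21/2}/(\sqrt2\,\Gamma(21/2))=149.981\ldots$;\\
$L$ & The lattice $\even_{2,18}\oplus\langle-2d\rangle$;\\
$M(m,\gamma)$ & The multiplicity of a zero of an automorphic form;\\
$\mu(i)$ & The M\"obius function;\\
$\ord\Phi$ & The order of $\Phi$ along the unigonal hyperplane $u^\perp$;\\
$\phi(x)$ & A normalized Bessel function;\\
$r(\Phi)$ & $(k+\ord\Phi)/k$, for $\Phi$ of weight $k$;\\
$\sigma_9(n)$ & The sum of the ninth powers of the divisors of $n$;\\
$w(m)$ & $\kappa\, m^{19/2}/\sqrt d$.
\end{longtable}

\addtocounter{chapter}{-1}
\chapter{Summary of Results}

Let $\FF_{2d}$ be the moduli space of quasi--polarized K3 surfaces of
degree $2d$.  The surfaces of Picard rank at least $2$ fill out
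countably many irreducible divisors, the {\it Noether--Lefschetz
divisors}.  Maulik and Pandharipande \cite{MP} conjectured that these
span $\Pic(\FF_{2d})\otimes\QQQ$, and Bergeron, Li, Millson and Moeglin
\cite{BLMM} proved it.  Their non--negative combinations form the {\it
Noether--Lefschetz cone}, which is contained in the cone of all
effective divisors.

Peterson \cite{Pe} asked whether the Noether--Lefschetz cone is
finitely generated, and whether it is the whole effective cone.
Bruinier and M\"oller \cite{BM} proved finite generation.  Barros,
Beri, Flapan and Williams \cite{BBFW} described generators and computed
them in low degrees, and Barros, Flapan and Zuffetti \cite{BFZ} showed
that many Noether--Lefschetz divisors span extremal rays of the
pseudo--effective cone.  To our knowledge the two cones have not been
shown to differ in any degree.  Our main result (Theorem \ref{main}) is
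that they almost always do.

\begin{quote}\it
If $d=3$ or $d\ge5$ then $\FF_{2d}$ contains an irreducible divisor
whose class is not a non--negative combination of Noether--Lefschetz
divisors.
\end{quote}

Our strategy resembles that of Barnard's dissertation \cite{Ba}.  There, a
converse theorem for the singular theta correspondence replaces an
invariant object with singularities along Heegner divisors by a
vector--valued modular form with a pole at the cusp.  Multiplying this
form by a holomorphic one then limits what the singularities can be.
Barnard multiplies by $\Delta(\tau)$ to bound the dimension of a
Lorentzian lattice with a Weyl vector, and by an Eisenstein series to
search for forms of singular weight.  We use similar steps to bound an
order of vanishing.  As our lattices have signature $(2,19)$, the
converse theorem we need is Bruinier's \cite{Br}, and the spectral
conjecture assumed in \cite{Ba} plays no part.  The pairing with
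holomorphic forms is due to Borcherds \cite{Bo2}, and the use of the
sign of the Eisenstein coefficients to Bruinier and Kuss \cite{BK}.

Here is an outline.  For an automorphic form $\Phi$ of weight $k$ on
$\FF_{2d}$, let $\ord\Phi$ be its order along the unigonal divisor
(measured on the period domain), and set $r(\Phi)=(k+\ord\Phi)/k$.  If
the two cones were equal, the forms vanishing only on
Noether--Lefschetz divisors would attain values of $r$ as large as any
other forms do.

In Chapter $2$ we show that these special forms satisfy
$$r(\Phi)\le 1.763\,\sqrt d\qquad (d\ge3).$$
An Eisenstein series divides the weight $k$ among the zeros of $\Phi$,
and the product of a unary theta function with $E_{10}$ does the same
for $k+\ord\Phi$.  We compare the two expressions one divisor at a
time.  The largest quotient comes from the divisor of nodal surfaces.
Poincar\'e series show that this divisor cannot account for all of the
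weight, which leads to the bound
$$r(\Phi)\le1.535\,d^{10/19}\qquad(d=3\hbox{ or }d\ge5).$$
These two bounds are the new part of the argument.  The second needs a
short numerical table, the data for which are in Appendix \ref{data}.

In Chapter $3$ we produce forms with $r(\Phi)\ge1.536\,d^{10/19}$.  We
do this by counting Taylor coefficients along a mirror, a technique
taken from Gritsenko, Hulek and Sankaran \cite{GHS1,GHS2}; see also Ma
\cite{Ma}.  The main theorem follows.  We finish by explaining why this
comparison says nothing when $d=1,2,4$.

\chapter{Introduction}

This chapter fixes notation, states the results we quote and estimates
the coefficients of some Poincar\'e series.  Unless we say otherwise,
$d\ge3$.

\section{Lattices and Divisors}

Let $L=\even_{2,18}\oplus\ZZZ\ell$ with $\ell^2=-2d$, and put
$u=\ell/2d$.  We use the generator $u$ to identify $L^*/L$ with
$\ZZZ/2d\ZZZ$.  Let $\DD$ be one of the two components of
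$$\{[Z]\in\mathbb{P}(L\otimes\CCC):(Z,Z)=0,\ (Z,\bar Z)>0\},$$
and let $\Gamma$ consist of the automorphisms of $L$ which preserve
$\DD$ and fix $L^*/L$ pointwise.  Then $\FF_{2d}=\Gamma\backslash\DD$.
It is a quasi--projective variety with finite quotient singularities,
so each of its divisors has a class in $\Pic(\FF_{2d})\otimes\QQQ$.

A vector $\lambda\in L^*$ of negative norm cuts out a hyperplane
$\lambda^\perp\subset\DD$.  The images of these hyperplanes in
$\FF_{2d}$ are the {\it Noether--Lefschetz divisors}.  The {\it type} of
$\lambda$ is the pair $(-\lambda^2/2,\ \lambda+L)$.  It belongs to
$$I=\{(m,\gamma):\ \gamma\in\ZZZ/2d\ZZZ,\ \ m\in\ZZZ+\gamma^2/4d,\ \ m>0\}.$$
Since $L$ splits two hyperbolic planes, the primitive vectors of $L^*$
of any given type form exactly one $\Gamma$--orbit (this is Eichler's
criterion, \cite[Proposition 3.3]{GHS3}).  The {\it Heegner divisor}
$H(m,\gamma)$ is the sum of $\lambda^\perp$ over all vectors of type
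$(m,\gamma)$, primitive or not.

\ex The vector $u$ has type $(1/4d,1)$.  It gives the {\it unigonal}
divisor, where the surface has an isotropic divisor class of degree
$1$.  Primitive vectors of type $(1,0)$ give the {\it nodal} divisor.
\medskip

By an {\it automorphic form of weight $k>0$} we mean a non--zero
$\Gamma$--invariant holomorphic function $\Phi$ on the cone over $\DD$
which is homogeneous of degree $-k$.  We write $\ord\Phi$ for its order
of vanishing along $u^\perp$ and define its {\it ratio} by
$$r(\Phi)={k+\ord\Phi\over k}.$$

Call $\Phi$ a {\it Heegner form} if its zero set is a union of
hyperplanes $\lambda^\perp$.  In this case let $M(m,\gamma)\ge0$ be its
order along $\lambda^\perp$, for $\lambda$ primitive of type
$(m,\gamma)$.  The function $M$ has finite support and is even in
$\gamma$.  Define
\begin{equation}\label{fM}
f(m,\gamma)=\sum_{i\ge1}\mu(i)M(i^2m,i\gamma),\qquad\hbox{so that}\qquad
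M(m,\gamma)=\sum_{i\ge1}f(i^2m,i\gamma).
\end{equation}
The divisor of $\Phi$ is then ${1\over2}\sum_If(m,\gamma)H(m,\gamma)$.

Modular forms will give us linear relations among the numbers $f$, but
only the numbers $M$ are known to be non--negative.  To pass between
them, define the {\it primitive part} of a function $a$ on $I$ by
$$a^\flat(m,\gamma)=\sum_{i\ge1}\mu(i)
\sum_{\substack{(n,\delta)\in I\\ i^2n=m,\ i\delta=\gamma}}a(n,\delta).$$
We also set
$$w(m)={\kappa\,m^{19/2}\over\sqrt d},\qquad
\kappa={(2\pi)^{21/2}\over\sqrt2\,\Gamma(21/2)}=149.981\ldots.$$

\begin{lemma}\label{flat}
We have $\sum_Ifa=\sum_IMa^\flat$.  If $G$ is a function on $I$ with
$|G|\le1.01$, then
$$\left|(wG)^\flat/w-G\right|\le4\cdot10^{-6}.$$
\end{lemma}
\begin{proof}
The identity is (\ref{fM}) with the order of summation changed.  The
equation $i\delta=\gamma$ has at most $i$ solutions in a cyclic group,
and $w(m/i^2)=i^{-19}w(m)$.  So the terms with $i\ge2$ contribute at
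most $1.01(\zeta(18)-1)<4\cdot10^{-6}$ to $(wG)^\flat/w$.
\end{proof}

\section{Vector--Valued Modular Forms}

Let $\rho$ be the Weil representation of $\mathrm{Mp}_2(\ZZZ)$ for the
positive definite lattice $\langle2d\rangle$.  It is unitary, and the
usual generators act on the basis $\ee_\gamma$,
$\gamma\in\ZZZ/2d\ZZZ$, by
$$\rho(T)\ee_\gamma=\e(\gamma^2/4d)\,\ee_\gamma,\qquad
\rho(S)\ee_\gamma={\e(-1/8)\over\sqrt{2d}}
\sum_\delta\e(-\gamma\delta/2d)\,\ee_\delta.$$
The Weil representation $\rho_L$ of $L$ is dual to $\rho$.  Suppose that
$g$ lies over $\left(\begin{smallmatrix}a&b\\c&h\end{smallmatrix}\right)$
with $c>0$.  By Shintani's formula \cite{Sh}, the $(\gamma,\delta)$
entry of $\rho(g)$ has absolute value
\begin{equation}\label{shintani}
{1\over\sqrt{2dc}}\left|\sum_{s\bmod c}
\e\left({ads^2+(a\gamma-\delta)s\over c}\right)\right|\le\sqrt{c\over2d}.
\end{equation}

\ex The series $\theta(\tau)=\sum_{s\in\ZZZ}q^{s^2/4d}\ee_s$ has weight
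$1/2$ and type $\rho$.  Its product with
$E_{10}=1-264\sum_{n\ge1}\sigma_9(n)q^n$ is a holomorphic form of weight
$21/2$ and type $\rho$, with constant term $\ee_0$.

\section{Poincar\'e Series}

The other forms we need are Poincar\'e series of weight $21/2$.  Their
coefficients involve the function
\begin{equation}\label{phi}
\phi(x)=\sum_{j\ge0}{\Gamma(21/2)\,(-4\pi^2x)^j\over j!\,\Gamma(j+21/2)}
=\Gamma(21/2)\,(2\pi\sqrt x)^{-19/2}J_{19/2}(4\pi\sqrt x).
\end{equation}
The series gives $0.00663<\phi(1)<0.00664$.

\begin{lemma}\label{bessel}
For $x\ge0$ we have $|\phi'(x)|<3.76$.  The function $\phi$ decreases on
$[0,1]$.  If $0\le n\le1$ and $x\ge n$ then $|\phi(x)|\le\phi(n)$.
\end{lemma}
\begin{proof}
The derivative $\phi'$ is $-8\pi^2/21$ times the function obtained from
(\ref{phi}) by raising the order of the Bessel function to $21/2$, still
normalized to be $1$ at $x=0$.  By Poisson's integral that function is
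bounded by $1$, which proves the first claim.  The first positive zero
of $J_{21/2}$ is $15.03\ldots>4\pi\sqrt{1.4}$, so $\phi$ decreases on
$[0,1.4]$.  For $x\ge1.4$ the bound $|J_{19/2}|\le1$ gives
$|\phi(x)|\le0.0297\,x^{-19/4}<0.0061<\phi(1)$.  The last claim follows
from these two facts.
\end{proof}

For $(n,\delta)\in I\cup\{(0,0)\}$ put
$v_\delta={1\over2}(\ee_\delta+\ee_{-\delta})$ and
$$P_{n,\delta}=\sum_{g\in\langle T,S^2\rangle\backslash\mathrm{Mp}_2(\ZZZ)}
(q^nv_\delta)\big|_{21/2,\,\rho}\ g.$$
This is a holomorphic form of weight $21/2$ and type $\rho$.  It is an
Eisenstein series if $n=0$ and a cusp form otherwise.

\begin{lemma}\label{poincare}
We have
$$P_{n,\delta}=q^nv_\delta-\sum_{(m,\gamma)\in I}
w(m)K(n,\delta;m,\gamma)\,q^m\ee_\gamma,$$
where
$$\left|K(n,\delta;m,\gamma)-\cos(\pi\gamma\delta/d)\,\phi(mn)\right|
\le\epsilon:=0.001014.$$
If $d$ is odd and $\gamma=\delta=0$ then $\epsilon$ can be replaced by
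$0.000038$.
\end{lemma}
\begin{proof}
The standard computation of the Fourier expansion (see
\cite[Chapter 1]{Br}) shows that the cosets with $c>0$ contribute
$$\e(-21/8)\,{(2\pi)^{21/2}m^{19/2}\over\Gamma(21/2)}
\sum_{c\ge1}c^{-21/2}H_c\,\phi(mn/c^2)$$
to the coefficient of $q^m\ee_\gamma$.  Here
$$H_c=\sum_{h\in(\ZZZ/c\ZZZ)^\times}
\langle\rho(g)^{-1}v_\delta,\ee_\gamma\rangle\,
\e\left({na+mh\over c}\right),\qquad
g=\left(\begin{pmatrix}a&b\\c&h\end{pmatrix},\sqrt{c\tau+h}\right).$$
Taking $g=S$ gives $H_1=\e(1/8)(2d)^{-1/2}\cos(\pi\gamma\delta/d)$.  As
$\e(-20/8)=-1$, the term $c=1$ is
$-w(m)\cos(\pi\gamma\delta/d)\phi(mn)$.

For $c\ge2$, (\ref{shintani}) gives $|H_c|\le(c-1)\sqrt{c/2d}$.  Since
$|\phi|\le1$, these terms change $K$ by at most
$$\sum_{c\ge2}(c-1)c^{-10}=\zeta(9)-\zeta(10)<0.001014.$$
If $d$ is odd and $\gamma=\delta=0$, the sum in (\ref{shintani})
vanishes for $c=2$.  We may then subtract $2^{-10}$ from this bound.
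\end{proof}

We only ever pair these series with real numbers, so from now on $K$
denotes its real part.

\section{The Singular Theta Correspondence}

Borcherds' singular theta lift \cite[Theorem 13.3]{Bo1} produces
automorphic forms whose divisors are combinations of Heegner divisors.
Bruinier proved that, for a lattice of signature $(2,n)$, $n\ge3$, which
splits two hyperbolic planes, it produces all of them.  For our lattice
this reads as follows.

\begin{theorem}[{Bruinier \cite[Theorem 5.12]{Br}}]\label{converse}
Let $\Phi$ be a Heegner form of weight $k$, with $f$ as in
{\rm(\ref{fM})}.  There is a modular form $F(\tau)$ of weight $-17/2$
and type $\rho_L$, holomorphic on the upper half plane, whose singular
part at the cusp is $\sum_If(m,\gamma)q^{-m}\ee_\gamma$ and whose
$q^0\ee_0$--coefficient is $2k$.
\end{theorem}

\begin{corollary}\label{pairing}
If $a_0\ee_0+\sum_Ia(m,\gamma)q^m\ee_\gamma$ is a holomorphic modular
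form of weight $21/2$ and type $\rho$, then
$$2ka_0+\sum_If(m,\gamma)a(m,\gamma)=0.$$
In particular, if we set $f(0,0)=2k$, then for all
$(n,\delta)\in I\cup\{(0,0)\}$
\begin{equation}\label{selfdual}
f(n,\delta)=\sum_{(m,\gamma)\in I}f(m,\gamma)\,w(m)\,K(n,\delta;m,\gamma).
\end{equation}
\end{corollary}
\begin{proof}
Contracting the given form with $F$ yields a scalar form of weight $2$
for $\mathrm{SL}_2(\ZZZ)$ whose only pole is at the cusp.  Its constant
term vanishes by the residue theorem.  For (\ref{selfdual}) take the
form to be $P_{n,\delta}$.
\end{proof}

\chapter{The Ratio of a Heegner Form}

In this chapter $\Phi$ is a Heegner form of weight $k$, and we bound
$r(\Phi)$ from above.  We measure its zeros by the non--negative numbers
$$p(m,\gamma)={M(m,\gamma)\,w(m)\over2k}.$$
Up to a small error, $p(m,\gamma)$ is the fraction of the weight for
which the zeros of type $(m,\gamma)$ are responsible.

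\section{Two Linear Relations}

The first relation comes from the Eisenstein series.

\begin{lemma}\label{mass}
$\sum_Ip\le1.0011$.
\end{lemma}
\begin{proof}
Put $G=K(0,0;\,\cdot\,)$, so that $|G-1|\le\epsilon$.  By
(\ref{selfdual}) and Lemma \ref{flat},
$$1=\sum_Ip\cdot(wG)^\flat/w\ge(1-\epsilon-4\cdot10^{-6})\sum_Ip.\qedhere$$
\end{proof}

The second comes from $\theta E_{10}$.  Define
$$b(m,\gamma)=\sum_{\substack{s\equiv\gamma\ (2d),\ n\ge1\\ n+s^2/4d=m}}\sigma_9(n),
\qquad\beta(m,\gamma)={b(m,\gamma)\over m^{19/2}}.$$

\begin{lemma}\label{ratio}
$r(\Phi)\le1.7603\,\sqrt d\,\sum_Ip\beta$.
\end{lemma}
\begin{proof}
Corollary \ref{pairing}, applied to $\theta E_{10}$, says that
$$2k+\sum_{s\ne0}f(s^2/4d,s)=264\sum_Ifb.$$
By (\ref{fM}) the sum on the left is $2M(1/4d,1)=2\ord\Phi$.  Therefore
$$r(\Phi)={264\over2k}\sum_IMb^\flat.$$
From the definition of the primitive part, $b^\flat$ is given by the
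same sum as $b$ with $\sigma_9(n)$ replaced by
$$\sum_{i\mid s,\ i^2\mid n}\mu(i)\sigma_9(n/i^2)
=\sigma_9(n)\prod_{l}\left(1-{\sigma_9(n/l^2)\over\sigma_9(n)}\right),$$
where $l$ runs over the primes with $l\mid s$ and $l^2\mid n$.  Thus
$b^\flat\le b$.  As $M\ge0$ we get
$r(\Phi)\le(264/\kappa)\sqrt d\sum p\beta$, and $264/\kappa<1.7603$.
\end{proof}

We next show that $\beta$ is largest at the nodal divisor.  Put
$$\beta_d=\max\left\{0.709,\ (1+1/4d)^{-19/2}\right\}<1.$$

\begin{lemma}\label{beta}
We have $\beta(1,0)=1$, and $\beta(m,\gamma)=0$ for $m<1$.  For every
$(m,\gamma)\ne(1,0)$ we have $\beta(m,\gamma)\le\beta_d$.
\end{lemma}
\begin{proof}
If $m<2$ then only $n=1$ occurs in $b$.  This settles $m\le1$.  If
$1<m<2$ then $s$ is non--zero and determined up to sign.  When one sign
occurs, $\beta=m^{-19/2}$ with $m\ge1+1/4d$.  When both occur, $d$
divides $s$, so $m\ge1+d/4\ge7/4$ and $\beta=2m^{-19/2}<0.01$.

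Now let $m\ge2$.  We have
$\sigma_9(n)\le\zeta(9)n^9\le\zeta(9)m^9\exp(-9s^2/4dm)$.  Poisson
summation gives
$$\beta(m,\gamma)\le{\zeta(9)\over\sqrt m}\sum_{s\equiv\gamma\ (2d)}e^{-9s^2/4dm}
\le\zeta(9)\sqrt{\pi\over9d}\ \sum_{j\in\ZZZ}e^{-\pi^2mj^2/9d}.$$
The last expression decreases with $m$.  By Poisson summation again, its
value at $m=2$ is $\zeta(9)\,2^{-1/2}\sum_je^{-9dj^2/2}<0.709$.
\end{proof}

\begin{theorem}\label{sqrt}
For $d\ge3$ every Heegner form satisfies $r(\Phi)\le1.7623\,\sqrt d$.
\end{theorem}
\begin{proof}
Combine Lemmas \ref{mass}, \ref{ratio} and \ref{beta}.
\end{proof}

\nb This already suffices for the main theorem when $d\ge191$.  The rest
of the chapter is needed only for smaller degrees.

\section{The Nodal Divisor}

Theorem \ref{sqrt} is close to an equality only if most of the weight
comes from the nodal divisor, or from types with $m$ just above $1$.
Equation (\ref{selfdual}) with $(n,\delta)=(1,0)$ obstructs this.  It
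says, roughly, that $p(1,0)\sqrt d/\kappa$ is the average of $\phi(m)$
with respect to $p$.  As $\phi(1)$ is only about $1/\kappa$, some of the
weight has to come from types with $m<1$, and there $\beta$ vanishes.
Very small $m$ would make up the average too cheaply, so we control
those types by their own Poincar\'e series.

Choose a cutoff $x$ with $1/4\le x<1$.  For $n<x$ put
$t(n)=w(n)(\phi(n)-\phi(x))$, which is positive, and define
$$B_0=\sum_{\substack{(n,\delta)\in I\\ n<x}}t(n),\qquad
B_1=\sum_{\substack{(n,\delta)\in I\\ n<x}}t(n)\phi(n).$$
These finite sums depend only on $d$ and $x$.  For $\eta\ge0$ set
\begin{align*}
T_1&=1-\eta\,\bigl(\sqrt d/150-0.0077-B_1\bigr),\\
T_2&=\eta\,\bigl(\phi(x)+B_0+0.0011\bigr),\\
T_3&=\beta_d+\eta\,(0.0077+B_1).
\end{align*}

\begin{proposition}\label{criterion}
Suppose that $3\le d\le190$ and $B_0\le0.01$.  Then
$$r(\Phi)\le1.7623\,\sqrt d\,\max\{T_1,T_2,T_3\}.$$
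If $d$ is odd, this remains true with $0.0067$ in place of $0.0077$ in
$T_1$.
\end{proposition}
\begin{proof}
Define a function on $I$ by
$$G(m,\gamma)=K(1,0;m,\gamma)
+\sum_{\substack{(n,\delta)\in I\\ n<x}}t(n)K(n,\delta;m,\gamma)
-\begin{cases}
1/w(1)&\hbox{if }(m,\gamma)=(1,0),\\
\phi(m)-\phi(x)&\hbox{if }m<x,\\
0&\hbox{otherwise.}
\end{cases}$$
Multiply by $fw$ and sum over $I$.  By (\ref{selfdual}) the first two
terms give $f(1,0)+\sum t(n)f(n,\delta)$, and the third term subtracts
the same amount.  Hence $\sum_IfwG=0$.

We have $\phi(x)\le\phi(1/4)<0.3743$ and $1/w(1)<0.1$, so Lemmas
\ref{bessel} and \ref{poincare} give $|G|<1$.  By Lemma \ref{flat} the
function $G^*=(wG)^\flat/w$ satisfies
$$\sum_IpG^*=0,\qquad G^*\le G+4\cdot10^{-6}.$$
It follows that $\sum p\beta=\sum p\,(\beta+\eta G^*)$.  We bound
$\beta+\eta G^*$ in three cases, using Lemmas \ref{bessel},
\ref{poincare} and \ref{beta}.

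\begin{enumerate}
\renewcommand{\labelenumi}{\roman{enumi}.}
\item If $m<1$ then $\beta=0$ and
$G\le\phi(x)+\epsilon+(1+\epsilon)B_0$.  So $\beta+\eta G^*\le T_2$.

\item If $m\ge1$ and $(m,\gamma)\ne(1,0)$ then $\beta\le\beta_d$.  Also
$|\phi(m)|\le\phi(1)$, and $|\phi(mn)|\le\phi(n)$ for $n<x$.  Thus
$G\le\phi(1)+\epsilon+B_1+\epsilon B_0$, and $\beta+\eta G^*\le T_3$.

\item If $(m,\gamma)=(1,0)$ then $\beta=1$, and the bound for $G$ in the
previous case is lowered by $1/w(1)>\sqrt d/150$.  So
$\beta+\eta G^*\le T_1$.  For odd $d$ the error in $K(1,0;1,0)$ is at
most $0.000038$, which gives the smaller constant.
\end{enumerate}
Lemmas \ref{mass} and \ref{ratio} finish the proof.
\end{proof}

\section{Choosing the Parameters}

\begin{theorem}\label{upper}
If $d=3$ or $d\ge5$ then every Heegner form satisfies
$$r(\Phi)\le1.535\,d^{10/19}.$$
\end{theorem}
\begin{proof}
Put $y_d=0.871\,d^{1/38}$, so that
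$1.7623\sqrt d\,y_d<1.535\,d^{10/19}$.  We have $y_d>1$ exactly when
$d\ge191$, and Theorem \ref{sqrt} covers this range.  In the remaining
degrees we find $x$ and $\eta$ for which $T_1$, $T_2$ and $T_3$ are all
at most $y_d$.

\medskip\noindent{\it The range $21\le d\le190$.}  Take $x=1/4$.  There
are at most $2d$ pairs $(n,\delta)$ with $n<x$.  By Lemma \ref{bessel},
$$t(n)\le{150\over\sqrt d}\cdot3.76\cdot n^{19/2}(x-n),$$
and the maximum of $n^{19/2}(x-n)$ is less than $0.037\,x^{21/2}$.  Hence
$$B_1\le B_0\le2\cdot10^{-5}\sqrt d<0.0003.$$
Let
$$\eta={1-y_d\over\sqrt d/150-0.008}.$$
Then $T_1\le y_d$.  The number $\eta$ decreases with $d$ and is less than
$2.5$ at $d=21$, so $T_2\le0.376\,\eta<0.94<y_d$.

For $T_3\le y_d$ it is enough that
$1-\beta_d\ge(1-y_d)/(1-1.2/\sqrt d)$.  We have
$$1-y_d\le-\log y_d\le{\log(191/d)\over38},\qquad
1-\beta_d\ge{2.375\over d+2.375},$$
the second by Bernoulli's inequality.  So it is enough that
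$$d\log(191/d)+\left(2.375\log(191/d)+{108.3\over\sqrt d}\right)\le90.25.$$
The first summand increases up to $d=191/e$, where it attains its maximum
$191/e$.  The bracket decreases.  On the intervals $[21,30]$, $[30,45]$
and $[45,190]$ the left side is therefore at most $55.6+28.9$,
$65.1+24.2$ and $70.3+19.6$ respectively.  Each of these is less than
$90$.

\medskip\noindent{\it The degrees $d=3$ and $5\le d\le20$.}  Use the
parameters in Table \ref{params}.  The bounds for $B_0$ and $B_1$ come
from Appendix \ref{data}.  The row $d=3$ uses the constant $0.0067$.  In
a row covering several degrees, $T_1$ and $y_d$ are evaluated at the
least degree and $T_3$ at the greatest.  This is the worst case, since
$T_1$ decreases with $d$ while $y_d$ and $\beta_d$ increase.
\end{proof}

\begin{table}[ht]
\small
$$
\begin{array}{|c||c|c||c|c|c||c|c|c||c|}
\hline
d & x & \eta & \phi(x) & B_0 & B_1 & T_1 & T_2 & T_3 & y_d\\
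\hline\hline
3 & 3/4 & 23 & .0352 & .0012 & .00031 & .8957 & .8625 & .8933 & .8965\\
5 & 3/4 & 16 & .0352 & .0085 & .0014 & .9071 & .7168 & .8546 & .9086\\
6 & 2/3 & 12 & .0552 & .0078 & .0012 & .9109 & .7692 & .8158 & .9130\\
7 & 4/7 & 9 & .0892 & .0007 & .0002 & .9124 & .8190 & .7877 & .9167\\
8 & 17/32 & 7.6 & .1083 & .0027 & .0004 & .9183 & .8520 & .8082 & .9199\\
9\hbox{--}14 & 1/2 & 6.8 & .1254 & .0040 & .0007 & .9212 & .8874 & .9024 & .9228\\
15\hbox{--}20 & 1/2 & 4 & .1254 & .0040 & .0007 & .9304 & .5220 & .9223 & .9353\\
\hline
\end{array}
$$
\caption{Parameters for small degrees.  The last column gives lower
bounds, and the six before it give upper bounds.}\label{params}
\end{table}

\ex Take a primitive vector of norm $2d$ in $E_8$, orthogonal to exactly
$2N$ roots.  It defines an embedding of $L$ in
$\even_{2,26}=\even_{2,18}\oplus E_8(-1)$.  The quasi--pullback
\cite{BKPS} of Borcherds' form of weight $12$ has weight $12+N$ and
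order $120-N$ along $u^\perp$.  Its square is a Heegner form with ratio
$132/(12+N)$.  For $d=3$ we have $N=37$ and the ratio is $2.693\ldots$,
while Theorem \ref{upper} gives the bound $2.74$.

\chapter{The Effective Cone}

In this chapter we construct automorphic forms whose ratio is too large
for a Heegner form, and interpret the result in terms of divisors.

\section{Counting Automorphic Forms}

Let $\mathcal{M}_k$ be the space of forms of weight $k$ for $\Gamma$,
together with $0$.  Let $\mathcal{M}'_k$ be the corresponding space for
$\mathrm{O}^+(\even_{2,18})$, the group of automorphisms of
$\even_{2,18}$ which preserve a component of its period domain.  We write
$\mathrm{B}_j$ for the Bernoulli numbers.

\begin{theorem}[{Gritsenko, Hulek and Sankaran \cite{GHS1}}]\label{HM}
Let $d>1$.  As $k\to\infty$ through even integers,
$$\dim\mathcal{M}_k={2V\over19!}\,k^{19}+O(k^{18}),\qquad
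\dim\mathcal{M}'_k={2V'\over18!}\,k^{18}+O(k^{17}),$$
where the Hirzebruch--Mumford volumes are
$$V=\left({d\over2}\right)^{10}\prod_{l\mid d}(1+l^{-10})\
\prod_{j=1}^{10}{|\mathrm{B}_{2j}|\over2j},\qquad
V'=2^{-9}\,{|\mathrm{B}_{10}|\over10}\ \prod_{j=1}^{9}{|\mathrm{B}_{2j}|\over2j},$$
with $l$ running over primes.
\end{theorem}

The formul\ae\ in \cite{GHS1} are stated for cusp forms.  The
Baily--Borel boundary has dimension $1$, so including the other forms
changes the dimensions only by $O(k)$.  From
$|\mathrm{B}_{10}|/10=1/132$ and $|\mathrm{B}_{20}|/20=174611/6600$ we
find
\begin{equation}\label{volumes}
{2V\over V'}={174611\over50}\,d^{10}\prod_{l\mid d}(1+l^{-10})>3492\,d^{10}.
\end{equation}
Define $R(d)=(1+2V/V')^{1/19}$.

\begin{lemma}\label{taylor}
Let $k$ be even and $\nu>0$.  The forms in $\mathcal{M}_k$ of order at
least $\nu$ along $u^\perp$ make up a subspace of codimension at most
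$$\sum_{0\le i<\nu,\ i\ \mathrm{even}}\dim\mathcal{M}'_{k+i}.$$
\end{lemma}
\begin{proof}
Let $\sigma$ be the reflection in $u^\perp$.  It preserves $L$ and $\DD$
and acts as $-1$ on $L^*/L$, so $-\sigma\in\Gamma$.  As $k$ is even,
every $\Phi\in\mathcal{M}_k$ is fixed by $\sigma$.  Its order along
$u^\perp$ is therefore even.

Suppose that $\Phi$ has order at least $i$.  The hyperplane $u^\perp$ is
the period domain of $\even_{2,18}$, and $\Phi(Z)/(u,Z)^i$ restricts to a
holomorphic function of degree $-k-i$ on the cone over it.  Each element
of $\mathrm{O}^+(\even_{2,18})$ extends to an element of $\Gamma$ which
fixes $u$, so the restriction lies in $\mathcal{M}'_{k+i}$.  It is zero
exactly when $\Phi$ has order greater than $i$.
\end{proof}

\begin{theorem}\label{lower}
For every $r<R(d)$ there is an automorphic form $\Phi$ with
$r(\Phi)\ge r$.  In particular there is one with
$r(\Phi)\ge1.536\,d^{10/19}$.
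\end{theorem}
\begin{proof}
We may assume that $r>1$.  Take $\nu=(r-1)k$ in Lemma \ref{taylor}.  By
Theorem \ref{HM} the subspace has dimension at least
$${2V-V'(r^{19}-1)\over19!}\,k^{19}+O(k^{18}),$$
which is positive for large even $k$.  The last statement follows from
(\ref{volumes}), because $1.536^{19}<3480$.
\end{proof}

\section{Divisors Outside the Noether--Lefschetz Cone}

Let $\pi:\DD\to\FF_{2d}$ be the quotient map, and let $U$ be the sum of
the distinct $\Gamma$--translates of $u^\perp$.  For an automorphic form
$\Phi$, the divisor $\operatorname{div}\Phi-(\ord\Phi)U$ is effective and
$\Gamma$--invariant.  So it equals $\pi^*E_\Phi$ for an effective
$\QQQ$--divisor $E_\Phi$ on $\FF_{2d}$.

\begin{lemma}\label{cone}
If the class of $E_\Phi$ lies in the Noether--Lefschetz cone then there
is a Heegner form $\Psi$ with $r(\Psi)\ge r(\Phi)$.
\end{lemma}
\begin{proof}
A rational vector which is a non--negative combination of rational
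vectors is such a combination with rational coefficients.  So there are
an integer $a>0$, an effective sum $N$ of Noether--Lefschetz divisors and
a rational function $g$ on $\FF_{2d}$ with
$\operatorname{div}g=N-aE_\Phi$.  The function $\Psi=\Phi^a\cdot\pi^*g$
has divisor $a(\ord\Phi)U+\pi^*N$.  It is therefore a Heegner form.  Its
weight is $a$ times that of $\Phi$, and $\ord\Psi\ge a\ord\Phi$.
\end{proof}

\begin{theorem}\label{main}
Suppose that $d=3$ or $d\ge5$.  Then there is an irreducible divisor on
$\FF_{2d}$ whose class in $\Pic(\FF_{2d})\otimes\RRR$ is not a
non--negative combination of Noether--Lefschetz divisors.
\end{theorem}
\begin{proof}
By Theorem \ref{lower} choose $\Phi$ with $r(\Phi)\ge1.536\,d^{10/19}$.
Theorem \ref{upper} and Lemma \ref{cone} show that $E_\Phi$ lies outside
the Noether--Lefschetz cone.  The cone is convex, so at least one
component of $E_\Phi$ lies outside it too.
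\end{proof}

\begin{corollary}
For these $d$, let $\overline{\FF}_{2d}$ be any normal
$\QQQ$--factorial compactification of $\FF_{2d}$.  Its effective cone in
$\Pic(\overline{\FF}_{2d})\otimes\RRR$ is not generated by the boundary
divisors and the closures of the Noether--Lefschetz divisors.
\end{corollary}
\begin{proof}
Otherwise, express the closure of the divisor in Theorem \ref{main} in
terms of these generators and restrict to $\FF_{2d}$.
\end{proof}

The ratio also measures how far apart the cones are.  Write $\omega$ for
the Hodge class, whose sections are the forms of weight $1$, and regard
$U$ as a $\QQQ$--divisor on $\FF_{2d}$.  Let $t_{\rm eff}(d)$ be the
supremum of the rational $t$ for which $\omega-tU$ is effective.  Define
$t_{\rm NL}(d)$ in the same way using the Noether--Lefschetz cone.

\begin{corollary}
For $d\ge3$ we have
$$1+t_{\rm NL}(d)\le1.763\,d^{1/2},\qquad
1+t_{\rm eff}(d)\ge1.536\,d^{10/19}.$$
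In particular $(1+t_{\rm eff}(d))/(1+t_{\rm NL}(d))$ tends to infinity
with $d$.
\end{corollary}
\begin{proof}
If $\omega-tU$ lies in the Noether--Lefschetz cone with $t\ge0$, then
clearing denominators gives a Heegner form of ratio at least $1+t$.  So
the first bound is Theorem \ref{sqrt}.  The class of $E_\Phi$ is
$k(\omega-(r(\Phi)-1)U)$, so the second is Theorem \ref{lower}.
\end{proof}

\section{The Remaining Degrees}

Better estimates in Chapter $2$ would not settle $d=1,2,4$.  In these
degrees the quasi--pullbacks described there have $N=63$, $42$ and $28$,
and so have ratios $1.76$, $2.44\ldots$ and $3.3$.  The dimension count
only reaches $1.59\ldots$, $2.21\ldots$ and $3.18\ldots$ (when $d=1$ the
volume $V$ has to be doubled).  A divisor outside the
Noether--Lefschetz cone, if there is one, must be found in some other
way.

\medskip\noindent{\bf Question.} Do the Noether--Lefschetz divisors
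generate the effective cones of $\FF_2$, $\FF_4$ and $\FF_8$?  The
divisor we obtain on $\FF_6$ is not explicit.  Can one be described in
terms of complete intersections of a quadric and a cubic?

\appendix
\chapter{Data for Small Degrees}\label{data}

The table lists the pairs $(n,\delta)\in I$ with $n<x$, for the cutoffs
used in Table \ref{params}.  They are found by reducing $\delta^2$ modulo
$4d$.  An entry $D^j$ means that $n=D/4d$ occurs for exactly $j$ classes
$\delta$.  The last two columns are upper bounds obtained by substituting
these values, and the series (\ref{phi}), into the definitions of $B_0$
and $B_1$.

\ex For $d=3$ we have $2w(1/3)=0.005079\ldots$, $\phi(1/3)=0.26375\ldots$
and $\phi(3/4)=0.03510\ldots$.  The terms with $n=1/12$ contribute less
than $10^{-8}$.  So $B_0<0.00117$ and $B_1<0.00031$.

$$
\begin{array}{|c|c|l|c|c|}
\hline
d & x & \hbox{\bf Pairs} & 10^4B_0 & 10^4B_1\\
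\hline\hline
3 & 3/4 & 1^2\ 4^2 & 12 & 3.1\\
5 & 3/4 & 1^2\ 4^2\ 5^1\ 9^2 & 85 & 14\\
6 & 2/3 & 1^4\ 4^2\ 9^2\ 12^1 & 78 & 12\\
7 & 4/7 & 1^2\ 4^2\ 8^2\ 9^2 & 7 & 2\\
8 & 17/32 & 1^2\ 4^4\ 9^2\ 16^2 & 27 & 4\\
\hline
9 & 1/2 & 1^2\ 4^2\ 9^3\ 13^2\ 16^2 & 25 & 5\\
10 & 1/2 & 1^4\ 4^2\ 9^4\ 16^2 & 13 & 3\\
11 & 1/2 & 1^2\ 4^2\ 5^2\ 9^2\ 12^2\ 16^2\ 20^2 & 23 & 5\\
12 & 1/2 & 1^4\ 4^4\ 9^2\ 16^4 & 8 & 2\\
13 & 1/2 & 1^2\ 4^2\ 9^2\ 12^2\ 13^1\ 16^2\ 17^2\ 25^2 & 16 & 3\\
14 & 1/2 & 1^4\ 4^2\ 8^2\ 9^4\ 16^2\ 25^4 & 29 & 5\\
\hline
15 & 1/2 & 1^4\ 4^4\ 9^2\ 16^4\ 21^2\ 24^2\ 25^2 & 27 & 6\\
16 & 1/2 & 1^2\ 4^4\ 9^2\ 16^4\ 17^2\ 25^2 & 10 & 3\\
17 & 1/2 & 1^2\ 4^2\ 8^2\ 9^2\ 13^2\ 16^2\ 17^1\ 21^2\ 25^2\ 32^2\ 33^2 & 26 & 5\\
18 & 1/2 & 1^4\ 4^2\ 9^6\ 16^2\ 25^4\ 28^2 & 16 & 4\\
19 & 1/2 & 1^2\ 4^2\ 5^2\ 9^2\ 16^2\ 17^2\ 20^2\ 24^2\ 25^2\ 28^2\ 36^2 & 21 & 5\\
20 & 1/2 & 1^4\ 4^4\ 9^4\ 16^4\ 20^2\ 25^2\ 36^4 & 25 & 5\\
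\hline
\end{array}
$$

\end{document}
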